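\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\SL}{{\mathcal{L}}}
\newcommand{\SN}{{\mathcal{N}}}
\newcommand{\SU}{{\mathcal{U}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\id}{{\operatorname{id}}}
\newcommand{\dist}{{\operatorname{dist}}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Flexibility for bracket generating distributions]{Flexibility for bracket generating distributions and their transverse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, in dimension at least $4$, the isotopy class of a bracket generating distribution is $C^0$--dense in its homotopy class. More precisely, every compactly supported homotopy of distributions that starts at a bracket generating one can be followed, up to an arbitrarily small uniform error, by a $C^0$--small isotopy. The statement is parametric and relative, and nothing is assumed about the rank or the growth vector. It is false for every bracket generating plane field in dimension $3$.

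We deduce a complete $h$--principle for transverse embeddings of any dimension and codimension, and we show that transversality to a given foliation is a homotopical question. This covers all Engel structures and all contact structures of dimension at least $5$, tight or not. In those dimensions we also determine which cooriented hyperplane fields are $C^0$--limits of contact structures.
\end{abstract}

\maketitle

\section{History of the problem and outline of the paper}

M. Gromov proposed in \cite[p. 84]{Gr} that maps transverse to a bracket generating distribution should satisfy the $h$--principle. His argument passes through tangent curves, and it has to be adapted because some of these are rigid \cite{BH}. The statement was proven for contact structures by Y. Eliashberg and N. Mishachev \cite{EM}, for Engel structures by \'A. del Pino and F. Presas \cite{dPP}, for analytic distributions by del Pino and T. Shin \cite{dPS}, and in general by A. Bhowmick \cite{Bh}.

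The situation changes if one asks for \emph{embeddings}. D. Bennequin's inequality \cite{Be} says that the $h$--principle fails for transverse knots in the standard contact $\R^3$. Transversality is a $C^0$--open condition on the distribution, and the inequality is one of several $C^0$--rigidity phenomena in dimension $3$. For instance, a contact structure on a closed $3$--manifold is isotopic to all those that are sufficiently $C^0$--close to it \cite{Col}, and the foliation of $\NS^2\times\NS^1$ by spheres is not a $C^0$--limit of contact structures \cite{ET}. It is natural to ask how much of this survives for Engel structures, for contact structures of higher dimension, or for other distributions.

There are partial answers. J. Mart\'inez-Aguinaga and del Pino \cite{MP} proved the $h$--principle for embedded transverse \emph{curves} in dimension at least $4$. R. Cardona and Presas \cite{CP} proved it for embeddings transverse to a contact structure, assuming either an overtwisted complement or an additional condition on the formal derivative. Transverse tori in Engel manifolds underlie the Engel--Lutz twist \cite{dPV}, and M. Kegel \cite{Ke} and R. Gompf \cite{Go} have studied them as analogues of transverse knots. Certain foliations of higher dimension were deformed to contact structures by M. Bertelson and G. Meigniez \cite{BM}.

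We prove that this kind of rigidity occurs in dimension $3$ only. Our main result, Theorem \ref{thm:main}, says that \emph{if $\SD$ is bracket generating and $\dim M\geq 4$, any compactly supported homotopy of $\SD$ through arbitrary distributions can be uniformly approximated by the pullbacks of $\SD$ under a $C^0$--small isotopy of $M$.} In Section \ref{sec:transverse} we deduce the complete $h$--principle for transverse embeddings (Theorem \ref{thm:emb}), its counterpart for foliations (Corollary \ref{cor:fol}), and approximation theorems for contact and Engel structures (Corollary \ref{cor:approx}). We also check that, for analytic distributions of rank at least $2$, both hypotheses are necessary.

In Section \ref{sec:main} the theorem is reduced to a local problem: to change $\SD$ while keeping its intersection with the level sets of a function $x$. We use maps that restrict to a diffeomorphism of each level set, so no double points can appear. If the rank is at least $3$, the levels of a suitable $x$ inherit a bracket generating distribution, and we can oscillate within them. If the rank is $2$, as in the Engel case, they inherit only a line field. Section \ref{sec:two} treats this case by choosing $x$ so that the line field has a repelling closed orbit, which amplifies small changes of $\SD$ into arbitrary ones.

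Some ingredients are borrowed. Lemma \ref{lem:average} is a form of Gromov's convex integration. Producing brackets by fast oscillation is classical in control theory \cite{SL}; compare \cite{AC} for diffeomorphism groups. Lemma \ref{lem:regular} is a pointwise version of results of E. Sontag \cite{So} and J.-M. Coron \cite{Cor}, and related statements are central to \cite{dPS,Bh}. Subsection \ref{ssec:construction} uses feedback and the controllability Gramian from linear control theory. We include proofs of all the versions that we need.

\section{Preliminaries} \label{sec:prelim}

\subsection{Families of distributions}

All objects are smooth unless stated otherwise. $M$ is a Riemannian $n$--manifold without boundary. Distributions have rank $r$ and corank $q=n-r\geq1$. The distance between two subspaces of $T_pM$ is the norm of the difference of their orthogonal projections, and $\dist$ denotes the supremum of the pointwise distances, for distributions or for maps.

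A distribution $\SD$ is \emph{bracket generating} at $p$ if its sections and their iterated brackets span $T_pM$. This forces $r\geq2$, and it persists near $p$ under $C^\infty$--small perturbations. Contact structures and Engel structures are bracket generating at every point.

We fix a compact manifold $K$ of parameters, possibly with corners. A \emph{family} of distributions, vector fields or diffeomorphisms of $M$ is a smooth $K$--family, regarded as an object on $K\times M$. Supports are subsets of $K\times M$. Differentials, brackets and pullbacks are taken along $M$.

\begin{definition}
Let $\SD$ and $\SD'$ be families of distributions and let $U\subset K\times M$ be open. We write $\SD\leadsto_U\SD'$ if there are families of diffeomorphisms $\phi_j$, compactly supported in $U$, with $\dist(\phi_j^*\SD,\SD')\to0$.
\end{definition}

This relation is closed under uniform limits of $\SD'$. It is also transitive: if $\phi_j^*\SD\to\SD'$, then $\psi^*\phi_j^*\SD\to\psi^*\SD'$ for each fixed compactly supported $\psi$. We use both facts without further mention.

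\begin{definition}
Let $x$ be a function on $U$ such that $dx|_\SD$ is nowhere zero. A family $\SD'$ is an \emph{$x$--tilt} of $\SD$ in $U$ if it agrees with $\SD$ outside a compact subset of $U$ and $\SD'\cap\ker dx=\SD\cap\ker dx$ on $U$.
\end{definition}

Writing $\SL=\SD\cap\ker dx$, this means that
\[ \SD=\SL\oplus\langle X\rangle,\qquad \SD'=\SL\oplus\langle X+Z\rangle,\qquad dx(X)=1,\quad dx(Z)=0, \]
with $Z$ compactly supported. If $\SD$ is the kernel of a surjective bundle--valued $1$--form $\theta$, then $\ker(\theta+dx\otimes\zeta)$ is an $x$--tilt for every section $\zeta$ compactly supported in $U$.

\subsection{An averaging lemma}

Given an object $X^s$ that depends on $s\in\R/\Z$, we write $X^{Nx}$ for the object whose value at $p$ is $X^{Nx(p)}(p)$.

\begin{lemma} \label{lem:average}
Let $U\subset K\times M$ be the domain of a family of charts having $x$ as first coordinate, and let $\SL\subset\ker dx$ be a family of distributions on $U$. For $s\in\R/\Z$, let $X^s$ be vector fields and $\psi^s$ diffeomorphisms of $U$ such that
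\[ dx(X^s)=1,\qquad x\circ\psi^s=x,\qquad \partial_s\psi^s\in\SL. \]
Assume that, outside a compact set, $X^s$ is independent of $s$ and $\psi^s=\id$. Set
\[ \SL^s=(\psi^s)^*\SL,\qquad \bar X=\int_0^1(\psi^s)^*X^s\,ds. \]
Then there are families of diffeomorphisms $\phi_N$, compactly supported in $U$, with
\[ \dist\big(\phi_N^*(\SL\oplus\langle X^{Nx}\rangle),\ \SL^{Nx}\oplus\langle\bar X\rangle\big)\longrightarrow0\quad\text{as }N\to\infty. \]
\end{lemma}
\begin{proof}
Write $\tilde X^s=(\psi^s)^*X^s$. The map $\Psi_N(p)=\psi^{Nx(p)}(p)$ preserves $x$ and is a diffeomorphism on each level, so it is a diffeomorphism. Its differential is $d\psi^s+N\,dx\otimes\partial_s\psi^s$, evaluated at $s=Nx$. The second term takes values in $\SL$, and therefore
\[ \Psi_N^*(\SL\oplus\langle X^{Nx}\rangle)=\SL^{Nx}\oplus\langle\tilde X^{Nx}\rangle. \]
Using the charts, define
\[ G_N(p)=p+\frac1N\int_0^{Nx(p)}(\tilde X^s-\bar X)(p)\,ds. \]
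The integral is periodic in its upper limit, is compactly supported in $p$, and has no $x$--component. For large $N$, the map $G_N$ is thus $C^1$--close to the identity on each level, and it is a compactly supported diffeomorphism of $U$. Moreover
\[ dG_N=\id+dx\otimes(\tilde X^{Nx}-\bar X)+O(1/N). \]
This map and its inverse are uniformly bounded. Up to $O(1/N)$, it fixes $\ker dx$ and sends $\bar X$ to $\tilde X^{Nx}$. The points $p$ and $G_N(p)$ are $O(1/N)$--close and have the same phase $Nx$. Hence $\phi_N=\Psi_N\circ G_N$ is as claimed.
\end{proof}

\subsection{Regular vector fields}

A section $Y$ of $\SD$ is \emph{regular} at $p$ if the vectors $(\operatorname{ad}_Y^jX)(p)$, for $j\geq0$ and $X$ a section of $\SD$, span $T_pM$. Below, \emph{flat} means having zero Taylor series at the origin.

\begin{lemma} \label{lem:regular}
Let $\SD$ be bracket generating at $p$ and let $0\neq v\in\SD_p$. Then $\SD$ has a local section $Y$ that is regular at $p$ and satisfies $Y(p)=v$.
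\end{lemma}
\begin{proof}
Fix a local frame $X_1,\dots,X_r$ of $\SD$. Consider the germs $u:(\R,0)\to\R^r$ with $\sum u_i(0)X_i(p)=v$, and let $P_u^t$ be the flow of $\sum u_i(t)X_i$. For $\lambda\in T_p^*M$ and a vector field $V$, set $h^u_{V}(t)=\lambda\big(((P_u^t)^*V)(p)\big)$. Let $A(u)$ be the space of those $\lambda$ for which all the $h^u_{X_i}$ are flat.

Choose $u$ minimising $\dim A(u)$. Finitely many linear equations suffice to define $A(u)$, and each involves a finite jet of $u$. Hence there is $m_0\geq1$ such that $A(\tilde u)\subset A(u)$ whenever $\tilde u-u=O(t^{m_0})$. By minimality, equality holds. Fix $\lambda\in A(u)$ and let $I$ be the set of vector fields $V$ such that $h_V^{\tilde u}$ is flat for all these $\tilde u$. It contains the $X_i$.

We claim that $V\in I$ implies $[X_i,V]\in I$. Add $\varepsilon t^m$, with $m\geq m_0$, to the $i$th component of $\tilde u$, and differentiate $h_V$ at $\varepsilon=0$. We find that
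\[ \int_0^ts^m\kappa(s,t)\,ds\quad\text{is flat, where}\quad \kappa(s,t)=\lambda\big([(P_{\tilde u}^s)^*X_i,(P_{\tilde u}^t)^*V](p)\big). \]
Each homogeneous Taylor component $\kappa_d$ of $\kappa$ then satisfies $\int_0^1s^m\kappa_d(s,1)\,ds=0$ for all $m\geq m_0$, so it vanishes. Thus $\kappa(t,t)=h^{\tilde u}_{[X_i,V]}(t)$ is flat, as claimed. Evaluating at $t=0$ shows that $\lambda$ annihilates all iterated brackets. Therefore $A(u)=0$.

Let $\gamma(t)=P_u^t(p)$, choose a function $\tau$ with $\tau(\gamma(t))=t$, and put $Y=\sum u_i(\tau)X_i$. Suppose that $\lambda$ annihilates all the $(\operatorname{ad}_Y^jX_i)(p)$. Its transport $\lambda(t)$ along $\gamma$ by the flow of $Y$ has $\lambda(t)(X_i)$ flat. The transport equations for this flow and for $P_u^t$ differ by the term $\sum u_i'(t)\lambda(t)(X_i)\,d\tau$, which is flat. So $\lambda\in A(u)=0$.
\end{proof}

\section{The $h$--principle for isotopies} \label{sec:main}

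Let $O\subset K\times M$ be open. A homotopy $\SD_t$, $t\in[0,1]$, of families of distributions is \emph{supported in $O$} if it is independent of $t$ outside a compact subset of $O$.

\subsection{A genericity result}

The following fact is well known.

\begin{lemma} \label{lem:generic}
Let $\SD_t$ be supported in $O$, with $\SD_0$ bracket generating. After a $C^\infty$--small perturbation, compactly supported in $O\times(0,1]$, every $\SD_t$ is bracket generating.
\end{lemma}
\begin{proof}
In a suitable chart $\R^r\times\R^q$, a distribution is spanned by fields $X_i=\partial_i+a_i$, with $a_i$ valued in $\R^q$. For $j\geq1$, the field $\operatorname{ad}_{X_1}^jX_2$ is valued in $\R^q$. It equals $\partial_1^ja_2$ plus a polynomial in the remaining derivatives of order at most $j$. Consequently, the map that sends an $\ell$--jet to the $q\times\ell$ matrix $(\operatorname{ad}_{X_1}^jX_2)_{j=1}^\ell$ is a submersion. The jets for which its rank is less than $q$ form a finite union of submanifolds of codimension at least $\ell-q+1$. Take this number larger than $\dim(K\times M\times[0,1])$.

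The set where $\SD_t$ is not bracket generating is a compact subset of $O\times(0,1]$. By Thom's transversality theorem, a small perturbation avoids these submanifolds over a compact neighbourhood of it. We cut the perturbation off in a slightly larger neighbourhood, using that the bracket generating condition is open.
\end{proof}

\subsection{The main theorem}

\begin{theorem} \label{thm:main}
Suppose that $\dim M\geq4$. Let $\SD_t$, $t\in[0,1]$, be a homotopy of families of distributions supported in an open set $O\subset K\times M$, with $\SD_0$ bracket generating. For every $\varepsilon>0$ there is a family of isotopies $\phi_t$, compactly supported in $O$, such that $\phi_0=\id$ and
\[ \dist(\phi_t,\id)<\varepsilon,\qquad\dist(\phi_t^*\SD_0,\SD_t)<\varepsilon\qquad\text{for all }t\in[0,1]. \]
In particular, if $M$ is closed, the $C^0$--closure of the isotopy class of a bracket generating distribution is its whole homotopy class.
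\end{theorem}

No condition is imposed on $\SD_t$ for $t>0$. For instance, it may be a foliation. The theorem will follow from a local statement about tilts.

\begin{definition}
Let $\SD$ be a distribution and let $B$ be an open neighbourhood of $p\in M$. A function $x$ defined near $p$ is \emph{admissible} for $(\SD,p,B)$ if there are an open neighbourhood $V\subset B$ of $p$, and an open neighbourhood $\SU$ of $\SD$ in the weak $C^\infty$--topology, with the following property. Let $K_0\subset K$ be open and let $\SE$ be a family with $\SE_k\in\SU$ for $k\in K_0$. Then $dx|_\SE$ is nowhere zero on $K_0\times V$, and $\SE\leadsto_{K_0\times B}\SE'$ for every $x$--tilt $\SE'$ of $\SE$ in $K_0\times V$.
\end{definition}

\begin{proposition} \label{prop:main}
Let $\dim M\geq4$, let $\SD$ be bracket generating at $p$, and let $B$ be an open neighbourhood of $p$. The differentials at $p$ of the functions admissible for $(\SD,p,B)$ span $T_p^*M$.
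\end{proposition}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textsl{Step I: $\SD_0\leadsto_O\SD_1$.} By Lemma \ref{lem:generic} we may assume that every $\SD_t$ is bracket generating. Let $S\subset O$ be a compact set outside of which the homotopy is constant, and fix $t_0\in[0,1]$.

Apply Proposition \ref{prop:main} to $\SD_{t_0}$ at each point of $S$. We obtain a finite cover of $S$ by open sets $K_\alpha\times V_\alpha\subset K_\alpha\times B_\alpha\subset O$. For each $\alpha$ there are admissible functions $x_{\alpha,1},\dots,x_{\alpha,n}$, with common neighbourhoods $V_\alpha$ and $\SU_\alpha$, whose differentials form a coframe on $V_\alpha$. We choose $K_\alpha$ so that $\SD_{t_0}$ belongs to $\SU_\alpha$ for all parameters in $\overline{K_\alpha}$.

For $t$ near $t_0$, let $\theta_t$ be the projection along $\SD_t$ onto the orthogonal complement of $\SD_{t_0}$. A fixed partition of unity gives
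\[ \theta_{t'}-\theta_t=\sum_{\alpha,i}dx_{\alpha,i}\otimes\zeta_{\alpha,i}, \]
where $\zeta_{\alpha,i}$ is compactly supported in $K_\alpha\times V_\alpha$ and tends to zero in $C^\infty$ as $t,t'\to t_0$. Add these terms to $\theta_t$ one at a time. If $t$ and $t'$ are close enough to $t_0$, all the resulting kernels lie in $\SU_\alpha$ over $K_\alpha$, for every $\alpha$. Each kernel is a tilt of the previous one, so $\SD_t\leadsto_O\SD_{t'}$. We conclude by compactness of $[0,1]$.

\textsl{Step II: the diffeomorphism can be chosen $C^0$--small.} Put $\varepsilon'=\varepsilon/(n+2)$. Cover $M$ by open sets $W_0,\dots,W_n$, each a disjoint union of open cells of diameter less than $\varepsilon'$. The open stars in the barycentric subdivision of a fine triangulation will do. Take a subordinate partition of unity $\chi_j$, and put $c_j=\chi_0+\dots+\chi_{j-1}$. Write $\SD_t=g_t\SD_0$, where the $g_t$ are orthogonal automorphisms of $TM$, equal to the identity for $t=0$ and outside $S$.

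Set $\SE_0=\SD_0$. Given a bracket generating $\SE_j$, the homotopy $g_{c_j+t\chi_j}g_{c_j}^{-1}\SE_j$ is supported in $O\cap(K\times W_j)$. Step I provides $\psi_j$, compactly supported in this set, such that $\SE_{j+1}=\psi_j^*\SE_j$ is $\varepsilon'$--close to $g_{c_{j+1}}g_{c_j}^{-1}\SE_j$. Since the $g_t$ are isometries, the errors add, and $\dist(\SE_{n+1},\SD_1)<\varepsilon$. Each $\psi_j$ preserves the cells of $W_j$, so $\psi_0\circ\dots\circ\psi_n$ is $\varepsilon$--close to the identity.

\textsl{Step III: the isotopy.} A small reparametrisation makes $\SD_t$ constant near $t=0$. Now use $K\times[0,1]$ as the parameter space. The homotopy $s\mapsto\SD_{st}$ is supported in $O\times(0,1]$. Applying Step II to it yields the required $\phi_t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main} in rank at least $3$}

In this case the proposition follows from the next two lemmas.

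\begin{lemma} \label{lem:levels}
Suppose that $dx|_{\SD_p}\neq0$ and that $\SD\cap\ker dx$ is bracket generating at $p$ as a distribution on the level set of $x$. Then $x$ is admissible.
\end{lemma}
\begin{proof}
Choose $\SU$ and a chart $V\subset B$, with first coordinate $x$, so that both hypotheses hold at all points of $V$ for all members of $\SU$. Let $\SE$ be a family as in the definition, and put $U=K_0\times V$ and $\SL=\SE\cap\ker dx$. Let $\mathcal A$ be the set of vector fields $Z\in\ker dx$, compactly supported in $U$, such that
\[ \SL\oplus\langle X\rangle\ \leadsto_U\ \SL\oplus\langle X+f(x)Z\rangle \]
for every $f:\R\to\R$ and every tilt $\SL\oplus\langle X\rangle$ of $\SE$, where $dx(X)=1$. It is a vector space, and it contains the space $\Gamma$ of compactly supported sections of $\SL$.

We claim that $[\Gamma,\mathcal A]\subset\mathcal A$. Let $A\in\Gamma$, $Z\in\mathcal A$, $\delta>0$ and $c(s)=\sqrt2\cos2\pi s$. Apply Lemma \ref{lem:average} to
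\[ \psi^s=\exp(\delta c(s)A),\qquad X^s=X+\delta^{-1}c(s)f(x)Z. \]
We have $\int_0^1 c=0$, $\int_0^1 c^2=1$ and $dx(A)=0$. Hence $\bar X=X+f(x)[A,Z]+O(\delta)$, while $\dist(\SL^s,\SL)=O(\delta)$. Since $Z\in\mathcal A$, it holds that $\SL\oplus\langle X\rangle\leadsto_U\SL\oplus\langle X^{Nx}\rangle$ for every $N$. Taking $\delta$ small and then $N$ large proves the claim.

Define $\Gamma_1=\Gamma$ and $\Gamma_{j+1}=\Gamma_j+[\Gamma,\Gamma_j]$. These spaces lie in $\mathcal A$. The identity $h[A,Z]=[A,hZ]-(Ah)Z$ shows inductively that they are $C^\infty(U)$--modules. Together they span $\ker dx$ at each point. By a partition of unity, every compactly supported section of $\ker dx$ belongs to $\mathcal A$.
\end{proof}

\begin{lemma} \label{lem:hypersurface}
Let $\SD$ be bracket generating at $p$, of rank $r\geq3$. Every $\xi\in T_p^*M$ with $\xi|_{\SD_p}\neq0$ is the differential at $p$ of a function satisfying the hypotheses of Lemma \ref{lem:levels}.
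\end{lemma}
\begin{proof}
By Lemma \ref{lem:regular} there is a regular $Y$ with $0\neq Y(p)\in\ker\xi$. Take coordinates $(y,w)\in\R\times\R^{n-1}$, centred at $p$, with $Y=\partial_y$. Complete $Y$ to a frame of $\SD$ by fields $X_1,\dots,X_{r-1}$ with no $y$--component, and write $e_i(y)=X_i(y,0)$. Regularity says that the Taylor coefficients of the $e_i$ span $\R^{n-1}$. We may assume that $\xi(e_1(0))=1$ and $\xi(e_i(0))=0$ for $i>1$. Complete the $e_i$ to a basis of $\R^{n-1}$ by constant vectors $f_1,\dots,f_q\in\ker\xi$.

Given a polynomial $v(y)$ with $v(0)=0$, let $\nu(y)$ be the covector that takes the value $1$ on $e_1(y)$, the value $v(y)$ on $e_2(y)$, and zero on the rest of the basis. Put $x(y,w)=\nu(y)w$, so that $dx(p)=\xi$. The distribution $\SD\cap\ker dx$ is spanned by
\[ \tilde Y=\partial_y-\frac{\nu'(y)w}{X_1x}X_1,\qquad\tilde X_i=X_i-\frac{X_ix}{X_1x}X_1\quad(i>1). \]
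The $y$--axis is an orbit of $\tilde Y$, and its conormal vectors are transported by $\lambda'=\lambda(e_1)\nu'$.

Suppose that $\SD\cap\ker dx$ is not bracket generating at $p$. Then some solution $\lambda$ has $\lambda(0)$ independent of $\nu(0)$ and annihilating all the $(\operatorname{ad}_{\tilde Y}^j\tilde X_i)(p)$. Thus the functions $\lambda(e_i-\nu(e_i)e_1)$ are flat. The Taylor series $\mu$ of $\lambda-\lambda(e_1)\nu$ is nonzero, it annihilates every $e_i$, and $\mu'$ is a multiple of $\nu$. In particular the $\mu(f_j)$ are constant.

Let $\mathcal S$ be the space of formal series $\mu$ with all $\mu(e_i)=0$ and all $\mu(f_j)$ constant. It has dimension $q$ and does not depend on $v$. By the previous paragraph, it suffices to find $v$ for which
\[ \mathcal S(v)=\{\mu\in\mathcal S:\ \mu'=\mu'(e_1)\nu\} \]
is zero. Choose $v$ minimising $\dim\mathcal S(v)$. As in Lemma \ref{lem:regular}, $\mathcal S(v+y^m)=\mathcal S(v)$ for large $m$. An element $\mu$ of this space satisfies
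\[ \mu'(e_2)=v\mu'(e_1)=(v+y^m)\mu'(e_1). \]
So $\mu'(e_1)=0$, and hence $\mu'=0$. The constant covector $\mu$ annihilates all the Taylor coefficients of the $e_i$, and therefore it vanishes.
\end{proof}

\section{Plane fields and their repelling orbits} \label{sec:two}

In this section $r=2$ and $q=n-2\geq2$. We introduce a stable dynamical configuration, show that it makes a function admissible, and then construct it near any given point.

\subsection{Sources}

Let $x$ be a function on an open set $U\subset M$ with $dx|_\SD$ nowhere zero. Suppose that $\SD=\langle Y,X\rangle$ on $U$, with $dx(Y)=0$ and $dx(X)=1$. The local flow $\Phi^t$ of $Y$ preserves $x$, so it acts on the rank $q$ bundle $\SN=\ker dx/\langle Y\rangle$. We record the turning of $\SD$ along the orbit of a point $m$ by the vectors
\[ w_t(m)=\big[(\Phi^t)^*X-X\big](m)\in\SN_m. \]
They satisfy
\begin{equation} \label{eq:cocycle}
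w_{s+t}(m)=w_s(m)+d\Phi^{-s}\,w_t(\Phi^sm).
\end{equation}

Let $\Sigma\subset U$ be a hypersurface transverse to $Y$, with coordinates $(x,z)\in[-\delta,\delta]\times\Delta$, where $\Delta\subset\R^q$ is a closed ball. Along $\Sigma$, the coordinate $z$ identifies $\SN$ with Euclidean $\R^q$.

\begin{definition}
$\Sigma$ is a \emph{source} at an interior point $p$ if there are positive numbers $c,\tau_0,\dots,\tau_q$ such that, for all $m\in\Sigma$:
\begin{enumerate}
\item[(a)] the backward orbit of $m$ returns to $\Sigma$, the first return $R(m)=\Phi^{-T(m)}m$ lies in $[-\delta,\delta]\times\operatorname{int}\Delta$, and $\|\partial_zR(m)\|<1/2$;
\item[(b)] $|w_{T(m)}(R(m))|<c$;
\item[(c)] the simplex with vertices $w_{-\tau_0}(m),\dots,w_{-\tau_q}(m)$ contains in its interior the closed ball of radius $3c$ about the origin;
\item[(d)] $R(p)\neq p$.
\end{enumerate}
\end{definition}

The maps $T$ and $R$ are smooth, $R$ preserves $x$, and $\partial_zR$ is the action of $d\Phi^{-T}$ on $\SN$. The backward orbits of $\Sigma$ fill a compact subset of $U$. Keeping $x$ and $\Sigma$ fixed, all four conditions persist under $C^\infty$--small perturbations of $\SD$.

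\begin{proposition} \label{prop:source}
If $U\subset B$ and there is a source at $p$, then $x$ is admissible for $(\SD,p,B)$.
\end{proposition}

The idea is that the backward orbit of $p$ spirals towards a closed orbit. Seen from $p$, the plane $\SD$ makes exponentially large excursions in all directions along this spiral. Averaging with exponentially small weights then produces any prescribed tilt near $p$, at a negligible cost elsewhere.

\begin{proof}
\textsl{Step I: an infinite flowbox.} On each level of $\Sigma$, the contraction $R$ has a unique fixed point $z_0(x)$, which depends continuously on $x$ and on the plane field. By (d), the distance $d$ from $p$ to the fixed point in its level is positive. Choose an open neighbourhood $Q\subset\operatorname{int}\Sigma$ of $p$, and a neighbourhood $\SU$ of $\SD$, such that for every member of $\SU$ conditions (a)--(d) hold and $3d/4<|z-z_0(x)|<5d/4$ on $Q$. Then $R^j(Q)\cap Q=\emptyset$ for all $j\geq1$. Hence, for small $\eta>0$,
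\[ Q\times(-\infty,\eta)\longrightarrow U,\qquad(m,y)\longmapsto\Phi^ym \]
is an open embedding. Shrinking $\SU$, we find a neighbourhood $V$ of $p$ that lies in the image of $Q\times(-\eta,\eta)$ for every member of $\SU$.

Let $\SE$ and $\SE'$ be families as in the definition of admissibility. From now on the flow and the flowbox are those of $\SE$. They depend smoothly on $k\in K_0$, and we include $k$ in the variable $m$. In the flowbox,
\[ \SE=\SE[a]:=\langle\partial_y,\ \partial_x+a(m,y)\cdot\partial_z\rangle,\qquad\SE'=\SE[a+b], \]
where $b$ is compactly supported in $\{y_-<y<y_+\}$ for some $-\eta<y_-<y_+<\eta$. Note that $w_y(m)=a(m,y)-a(m,0)$. Fix a compactly supported cutoff $\chi(m)\geq0$ that equals $1$ on the projection of the support of $b$. All estimates below are uniform for $m\in\operatorname{supp}\chi$ and $y\leq y_+$.

Errors have to be measured in $M$, and not in the flowbox. For $v\in\R^q$, let $\|v\|_{m,y}$ be the Riemannian norm of $d\Phi^y(v)\in\SN_{\Phi^ym}$. We work in a compact subset of $U$, so changing $a+b$ by $v$ at $(m,y)$ moves the plane by $O(\|v\|_{m,y})$. By \eqref{eq:cocycle},
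\begin{equation} \label{eq:norm}
\|a(m,s)-a(m,y)\|_{m,y}=\|w_{s-y}(\Phi^ym)\|.
\end{equation}

Write $R^jm=\Phi^{-T_j(m)}m$ for the $j$th backward return and set $v_j(m)=w_{T_j(m)}(R^jm)$. Equation \eqref{eq:cocycle} and conditions (a) and (b) give $|v_j|<c+|v_{j-1}|/2$. So $|v_j|<2c$ for all $j$. Every $y\leq y_+$ is within a bounded distance of some $-T_j(m)$, and thus \eqref{eq:cocycle} and \eqref{eq:norm} yield
\begin{equation} \label{eq:bounded}
\|a(m,y)-a(m,0)\|_{m,y}=O(1).
\end{equation}

\textsl{Step II: the weights.} Let $j$ be large; implied constants will not depend on it. For $i=0,\dots,q$, put $s_i(m)=-T_j(m)-\tau_i<y_-$. By \eqref{eq:cocycle},
\[ e_i(m):=\partial_zR^j(m)\big(a(m,s_i)-a(m,0)\big)=w_{-\tau_i}(R^jm)-v_j(m). \]
These vectors are bounded and, by (c), their simplex contains the ball of radius $c$ about the origin. Write its barycentric coordinates as $v\mapsto\lambda_i(m)+\ell_i(m)v$, with $\ell_i(m)$ linear. They lie in $[0,1]$ on that ball, so $\|\ell_i\|\leq\lambda_i/c\leq1/c$. Evaluating at $e_i$ gives $1\leq\lambda_i(1+|e_i|/c)$, so the $\lambda_i$ are bounded below by a positive constant. Moreover
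\[ \sum_i\lambda_ie_i=0,\qquad\sum_i\ell_i(v)e_i=v. \]

Fix a function $u(y)$ that equals $1$ for $y\leq y_-$, vanishes for $y\geq y_+$, and has negative derivative in between. Define
\[ g_i(m,y)=A\,2^{-j}\chi(m)\lambda_i(m)u(y)+\ell_i(m)\big(\partial_zR^j(m)\,b(m,y)\big). \]
The last term and its $y$--derivative are $O(2^{-j})$. Hence there is a constant $A$, independent of $j$, for which $\partial_yg_i\leq0$. Then $0\leq g_i=O(2^{-j})$, and
\begin{equation} \label{eq:solve}
\sum_ig_i(m,y)\big(a(m,s_i)-a(m,0)\big)=b(m,y).
\end{equation}
Consider the continuous function
\[ a_j(m,y)=a(m,y)+\sum_{i:\ s_i(m)\leq y}g_i(m,y)\big(a(m,s_i)-a(m,y)\big). \]
We claim that
\begin{equation} \label{eq:error}
\|a_j-(a+b)\|_{m,y}=O(2^{-j}).
\end{equation}
For $y\leq\min s_i$ the difference is zero. For $\min s_i\leq y\leq\max s_i$ we have $b=0$ and $|y-s_i|\leq\max\tau_i$, so \eqref{eq:norm} applies. For $y\geq\max s_i$, equation \eqref{eq:solve} shows that the difference is $-(\sum g_i)(a(m,y)-a(m,0))$, so \eqref{eq:bounded} applies. This proves the claim.

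\textsl{Step III: $a_j$ is a limit of averages.} Fix $j$ so large that $\sum g_i<1$. Everything in this step takes place in a fixed compact part of the flowbox, where all our norms are equivalent.

Take a partition $y_-=y_0<\dots<y_J=y_+$ of mesh less than a small $\kappa>0$. For each $i$ and each $l<J$, choose a smooth function $\sigma_{il}(m,y)$, nondecreasing in $y$, such that:
\begin{itemize}
\item $\sigma_{il}=y$ for $y\leq s_i(m)-\kappa$ and for $y\geq y_{l+1}$,
\item $|\sigma_{il}-s_i(m)|\leq\kappa$ for $s_i(m)-\kappa\leq y\leq y_l$.
\end{itemize}
Give it the weight $\mu_{il}(m)=g_i(m,y_l)-g_i(m,y_{l+1})\geq0$. Then
\begin{equation} \label{eq:convex}
a(m,y)+\sum_{i,l}\mu_{il}(m)\big(a(m,\sigma_{il}(m,y))-a(m,y)\big)
\end{equation}
converges uniformly to $a_j$ as $\kappa\to0$. Indeed, the indices $l$ with $y_l\geq y$ have total weight $g_i(m,y)+O(\kappa)$, and for them $\sigma_{il}$ is within $2\kappa$ of $\min(y,s_i)$. At most one $l$ has $y_l<y<y_{l+1}$, and its weight is $O(\kappa)$. The remaining indices contribute nothing.

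Now fix $\kappa$. For each $m$, mark consecutive arcs of lengths $\mu_{il}(m)$ in $\R/\Z$, starting at $0$. Convolve their characteristic functions with a bump function of width $\kappa'$. This gives smooth functions $\beta_{il}(m,s)\geq0$ that have sum at most $1$ and vanish for $m\notin\operatorname{supp}\chi$. Set
\[ \sigma^s(m,y)=y+(1-\kappa')\sum_{i,l}\beta_{il}(m,s)\big(\sigma_{il}(m,y)-y\big). \]
Since $\partial_y\sigma^s\geq\kappa'$, the maps $\psi^s(m,y)=(m,\sigma^s(m,y))$ are compactly supported diffeomorphisms. As $\kappa'\to0$, the average $\bar a(m,y)=\int_0^1a(m,\sigma^s(m,y))\,ds$ converges uniformly to \eqref{eq:convex}.

Apply Lemma \ref{lem:average} to these $\psi^s$, with $\SL=\langle\partial_y\rangle$ and $X^s=\partial_x+a\cdot\partial_z$. Here $\SL^s=\SL$, and $\bar X=\partial_x+\bar a\cdot\partial_z$ modulo $\SL$. Thus $\SE\leadsto_{K_0\times B}\SE[\bar a]$. Let $\kappa'\to0$, then $\kappa\to0$, and finally $j\to\infty$. By \eqref{eq:error} we obtain $\SE\leadsto_{K_0\times B}\SE'$.
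\end{proof}

\subsection{Construction of sources} \label{ssec:construction}

Let $I$ be an open interval containing $0$. Let $\Omega:I\to\R^q$ be a curve whose values on every open subinterval span $\R^q$. The next lemma is the essential use of the hypothesis $\dim M\geq4$.

\begin{lemma} \label{lem:steer}
Let $J\subset I$ be a compact interval, $u_0$ a function on $J$, and $z_0,z_1\in\R^q\setminus\{0\}$. There is a function $u$, equal to $u_0$ near $\partial J$, such that $z'=u\Omega$ has a nowhere vanishing solution on $J$ that goes from $z_0$ to $z_1$.
\end{lemma}
\begin{proof}
For each open subinterval $J'$, the linear map $C_c^\infty(J')\to\R^q$, $u\mapsto\int u\Omega$, is onto. So there is a solution with the required ends. It is nonzero on two short closed intervals at the ends of $J$. Given a small $e\in\R^q$, add to $u$ functions that are supported inside these two intervals, are linear in $e$, and have integrals $e$ and $-e$ against $\Omega$. This translates the middle part of the solution by $e$. A smooth curve has measure zero in $\R^q$ because $q\geq2$, so for almost every small $e$ the new solution avoids the origin.
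\end{proof}

\begin{lemma} \label{lem:model}
On $I\times\R\times\R^q$, with coordinates $(y,\xi,z)$, consider
\[ \SD_\Omega=\langle\partial_\xi,\ \partial_y+\xi\,\Omega(y)\cdot\partial_z\rangle. \]
For each $f\in(\R^q)^*$ there is a function $x$ with $dx(0)=d\xi-f\,dz$ that has a source at the origin.
\end{lemma}
\begin{proof}
\textsl{Step I: a closed tangent curve.} Choose $h_-<-d<0<d<h_+$ in $I$ with $\Omega(h_\pm)\neq0$. Consider a closed immersed curve in the $(y,\xi)$--plane made of two graphs $\xi_\pm(y)$ over $[h_-,h_+]$. We ask that $\xi_\pm=\pm\sqrt{(y-h_-)(h_+-y)}$ near the endpoints, and that $\xi_-=0$ near $[-d,d]$. Lift the two branches by $z_\pm'=\xi_\pm\Omega$, with $z_-(0)=0$ and $z_+(h_-)=z_-(h_-)$.

The difference of the lifts solves $z'=(\xi_+-\xi_-)\Omega$. A solution of this equation that vanishes at $h_-$ or $h_+$ is nonzero at the nearby points. By Lemma \ref{lem:steer}, we can choose $\xi_+$ so that $z_+-z_-$ vanishes at both endpoints and nowhere else. The lift is then an embedded circle $\gamma$, tangent to $\SD_\Omega$, that contains the segment $[-d,d]\times\{0\}\times\{0\}$.

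Since $\SD_\Omega/T\gamma$ is orientable, a partition of unity gives a function $x_0$ near $\gamma$ that vanishes on $\gamma$, has $dx_0|_{\SD_\Omega}\neq0$, and equals $\xi$ near the segment. Let $F$ be a compactly supported function $(-d,d)\to(\R^q)^*$. On a thin neighbourhood of $\gamma$, define $x=\xi-F(y)z$ near the segment and $x=x_0$ elsewhere. In the coordinates $(y,x,z)$ near the segment we may take
\[ X=\partial_x,\qquad Y=\partial_y+(x+F(y)z)\,\Omega(y)\cdot\partial_z. \]
Elsewhere we take $X$ and $Y$ independent of $F$. The circle $\gamma$ is a closed orbit of $Y$. For $|t|\leq d$, the vector $w_t(0)$ is the value at $y=0$ of the solution of
\begin{equation} \label{eq:affine}
z'=(1+Fz)\,\Omega,\qquad z(t)=0.
\end{equation}

\textsl{Step II: expansion.} Fix a nonzero bump function $\beta\geq0$ supported in $(0,d)$, and put $G(y)=\int_0^y\beta\,\Omega\Omega^T$. The matrix $G_0=G(d)$ is positive definite. For $\rho\geq1$, define on $[0,d]$
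\[ H(y)=\big(G_0+(\rho-1)G(y)\big)G_0^{-1},\qquad F=(\rho-1)\beta\,\Omega^TG_0^{-1}H^{-1}. \]
Then $H'=\Omega FH$, $H(0)=\id$ and $H(d)=\rho\,\id$. So the flow across $[0,d]$ acts on $\SN$ as multiplication by $\rho$. Moreover $\|H^{-1}\|\leq\|G_0\|\,\|G_0^{-1}\|$, and hence
\[ |w_d(0)|=\Big|\int_0^dH^{-1}\Omega\Big|\leq c_0 \]
for a constant $c_0$ independent of $\rho$. We set $c=c_0+1$ and postpone the choice of $\rho$.

\textsl{Step III: the simplex.} Choose $0=\tau_{-1}<\tau_0<\dots<\tau_q<d$ with $\Omega(-\tau_i)\neq0$ for $i\geq0$. We define $F$ successively on the intervals $[-\tau_i,-\tau_{i-1}]$, with compact support in the interior of each.

Once $F$ is known on $[-\tau_{i-1},0]$, the value at $0$ of a solution of the differential equation in \eqref{eq:affine} is an invertible affine function of its value at $-\tau_{i-1}$. Prescribe any value at $0$ other than the one that corresponds to $z(-\tau_{i-1})=0$. Start from $z(-\tau_i)=0$ and leave the origin by solving $z'=\Omega$ for a short time. Then use Lemma \ref{lem:steer}, with $u_0=1$, to reach the required value at $-\tau_{i-1}$ without returning to the origin. This curve solves \eqref{eq:affine} for $F=(u-1)z^T/|z|^2$.

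Thus each $w_{-\tau_i}(0)$ can be prescribed arbitrarily, apart from one excluded value. We choose these vectors so that (c) holds at the origin.

\textsl{Step IV: the section.} The part of $\gamma$ that runs from $y=d$ forward to the origin carries data that do not depend on $\rho$. Therefore, for the return map to $\{y=0\}$ near the origin, \eqref{eq:cocycle} gives
\[ \partial_zR(0)=O(1/\rho),\qquad w_{T(0)}(0)=w_d(0)+O(1/\rho). \]
Fix $\rho$ so large that the inequalities in (a) and (b) hold at the origin. Next, change $F$ on a very short interval, keeping it bounded, so that $F=f$ near $y=0$. The change is small in $L^1$, so the conditions at the origin persist.

Take $\Sigma=\{y=0,\ |x|\leq\delta,\ |z|\leq\delta'\}$ with $\delta\ll\delta'\ll1$. Since $\gamma$ is embedded and $R(0)=0$, conditions (a), (b) and (c) hold on $\Sigma$. The fixed points of $R$ form a curve, so there is a small $z_*$ such that $(y,\xi,z)=(0,0,z_*)$ is an interior point of $\Sigma$ that is not fixed. At this point $dx=d\xi-f\,dz$. Translations in $z$ preserve $\SD_\Omega$, and we use one to move the point to the origin.
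\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in rank $2$]
Let $0\neq v\in\SD_p$ and take $Y$ from Lemma \ref{lem:regular}. In suitable flowbox coordinates $(y,\xi,z)$, centred at $p$ and contained in $B$, we have $Y=\partial_y$ and
\[ \SD=\langle\partial_y,\ \partial_\xi+a(y,\xi,z)\cdot\partial_z\rangle. \]
Write $a_0(y)=a(y,0,0)$ and $\Omega=a_0'$. By regularity, the Taylor coefficients of $\Omega$ at $0$ span $\R^q$. The same is true at every point of a small interval $I$, so $\Omega$ spans $\R^q$ on each open subinterval of $I$.

Pull $\SD$ back by $(y,\xi,z)\mapsto(y,\epsilon\xi,\epsilon z)$. As $\epsilon\to0$, the result converges in $C^\infty$, on compact subsets of $I\times\R\times\R^q$, to $\langle\partial_y,\partial_\xi+a_0(y)\cdot\partial_z\rangle$. Replacing the coordinate $z$ by $a_0(y)\xi-z$ turns this limit into $\SD_\Omega$. By Lemma \ref{lem:model}, it has finitely many functions with sources at the origin whose differentials span the annihilator of $\partial_y$. Sources persist, so the same holds for small $\epsilon>0$, and hence for $\SD$.

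By Proposition \ref{prop:source}, the differentials of admissible functions span a space that contains the annihilator of $v$. Two independent choices of $v$ give all of $T_p^*M$.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\section{Transverse embeddings and foliations} \label{sec:transverse}

\subsection{Embedded submanifolds}

Let $V$ be a compact manifold. A bundle map $TV\to TM$ is \emph{transverse} to $\SD$ if its composition with $TM\to TM/\SD$ has maximal rank everywhere. A \emph{formal transverse embedding} is an embedding $f:V\to M$ together with a path of monomorphisms $F_s:TV\to TM$ over $f$, $s\in[0,1]$, such that $F_0=df$ and $F_1$ is transverse. Genuine transverse embeddings correspond to constant paths.

\begin{theorem} \label{thm:emb}
Let $\SD$ be a bracket generating distribution on a manifold of dimension at least $4$, and let $V$ be any compact manifold. The inclusion of the space of transverse embeddings of $V$ into the space of formal transverse embeddings is a weak homotopy equivalence. This $h$--principle is $C^0$--close, relative in the domain, and relative in the parameter.
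\end{theorem}
\begin{proof}
Let $(f,F_s)$ be a smooth $K$--family of formal transverse embeddings. Suppose that it is genuine near a closed set $A\subset K\times V$. We deform it to a genuine family, relative to $A$. Taking $K$ to be a disc and $A=\partial K\times V$ then gives the weak equivalence.

Choose endomorphisms $b_s$ of $TM$ along the image of $f$ with $\partial_sF_s=b_sF_s$, vanishing wherever $\partial_sF_s$ does. Since $K\times V\to K\times M$ is an embedding, they extend to endomorphisms compactly supported in the complement $O$ of the image of $A$. Solving $\partial_sg_s=b_sg_s$, $g_0=\id$, gives automorphisms with $F_s=g_s\circ df$. The homotopy $\SD_s=g_s^{-1}\SD$ is supported in $O$, and $f$ is transverse to $\SD_1$.

Let $\phi_s$ be given by Theorem \ref{thm:main}. For small $\varepsilon$, the family $f$ is transverse to $\phi_1^*\SD$. That is, $\phi_1\circ f$ is transverse to $\SD$.

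It remains to follow the formal data. Choose automorphisms $h_s$ of $TM$, close to the identity, that carry $\phi_s^*\SD$ to $\SD_s$ and equal the identity wherever these two agree. Put $\tilde g_s=g_sh_s$, so that $\tilde g_s(\phi_s^*\SD)=\SD$. Linear interpolation joins $(f,F_s)$ to $(f,\tilde g_s\circ df)$ through formal transverse embeddings. Continue with
\[ \big(\phi_t\circ f,\ \ d\phi_t\circ\tilde g_t^{-1}\circ\tilde g_{t+s(1-t)}\circ df\big),\qquad t\in[0,1]. \]
At $s=0$ the monomorphism is $d(\phi_t\circ f)$. At $s=1$ it is transverse, because $d\phi_t\circ\tilde g_t^{-1}\circ\tilde g_1$ carries $\phi_1^*\SD$ to $\SD$. At $t=1$ it does not depend on $s$. The whole deformation is constant over $A$, and it moves $f$ by less than $\varepsilon$.
\end{proof}

\begin{remark}
For closed $V$, Theorem \ref{thm:emb} contains the $h$--principle for transverse \emph{maps} of \cite{dPP,dPS,Bh}, also when $\dim M=3$. Given a map $f$ and a transverse bundle map $F$ over it, apply the theorem to the graph of $f$ in $(V\times M,TV\oplus\SD)$, with the path $(\id,(1-s)df+sF)$. Then project to $M$.
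\end{remark}

\subsection{Foliations and $C^0$--limits}

Since the isotopy in Theorem \ref{thm:main} controls the distribution at every point, one can make all the leaves of a foliation transverse at the same time. We say that two distributions are transverse if their sum has the largest rank allowed by their dimensions. This condition is $C^0$--open, so we obtain:

\begin{corollary} \label{cor:fol}
Let $M$ be closed, of dimension at least $4$. Let $\SD$ be bracket generating and let $\SF$ be any foliation, or any distribution. Then $\SD$ is isotopic to a distribution transverse to $\SF$ if and only if it is homotopic to one. The isotopy can be chosen $C^0$--small.
\end{corollary}

We now combine Theorem \ref{thm:main} with two existence theorems for closed manifolds. By \cite{BEM}, a cooriented hyperplane field that admits a complex structure, as a vector bundle, is homotopic to an overtwisted contact structure. By \cite{CPPP}, a plane field spanned by two vectors of a global frame of a $4$--manifold is homotopic to an Engel structure.

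\begin{corollary} \label{cor:approx}
Let $M$ be closed.
\begin{enumerate}
\item If $\dim M\geq5$ is odd, a cooriented hyperplane field is a $C^0$--limit of contact structures if and only if it admits a complex structure.
\item If $\dim M\geq5$ and two contact structures $\xi$ and $\xi'$ are homotopic as hyperplane fields, then $\xi$ is a $C^0$--limit of contact structures isotopic to $\xi'$.
\item If $\dim M=4$, every plane field spanned by two vectors of a global frame is a $C^0$--limit of mutually isotopic Engel structures.
\end{enumerate}
\end{corollary}
\begin{proof}
Only the necessity in (1) is left to check. It holds because $C^0$--close subbundles are isomorphic, and cooriented contact structures are symplectic vector bundles.
\end{proof}

\begin{example}
The foliation of $\NS^2\times\NS^2\times\NS^1$ with leaves $\NS^2\times\NS^2$ is a $C^0$--limit of contact structures. On $\NS^5$, the standard contact structure is a $C^0$--limit of overtwisted ones, which are eventually transverse to the Hopf fibration. Each of these that is close enough to the standard structure is in turn a $C^0$--limit of structures isotopic to the standard one. \hfill{$\Box$}
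\end{example}

\subsection{Sharpness}

\begin{proposition} \label{prop:sharp}
Let $\SD$ have rank at least $2$. The conclusion of Theorem \ref{thm:main} fails for some compactly supported homotopy of $\SD$ in each of the following cases:
\begin{enumerate}
\item $\dim M=3$ and $\SD$ is bracket generating;
\item $\SD|_S\subset TS$ for some nonempty submanifold $S$ of positive codimension.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (1), $\SD$ is contact on some ball, where we write it as $\ker(dz-y\,dx)$. Using a cutoff function, homotope it inside the ball to a plane field $\SD_1$ that equals $\ker(dz+y\,dx)$ near the origin. For a contact structure transverse to $\partial_z$, parallel transport around a small square in the $(x,y)$--plane moves points up or down according to the orientation that the structure induces \cite[Section 1.3]{ET}. For a fixed square, the sign of this displacement is stable under $C^0$--small perturbations of $\SD_1$. So $\SD_1$ is not a limit of contact structures that induce the same orientation as $\SD$.

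In case (2), take a ball in which $S$ is closed and a point $p\in S$ in it. Homotope $\SD$ inside the ball to some $\SD_1$ that is bracket generating at $p$. By the proof of Chow's theorem, there are $n$ sections of $\SD_1$ whose successive flows, starting at $p$, embed a small closed $n$--ball of times into a small neighbourhood of $p$. If $\phi^*\SD$ is $C^0$--close to $\SD_1$ and $\phi$ is $C^0$--close to the identity, project these sections to $\phi^*\SD$ and start at $\phi^{-1}(p)$. The resulting map is uniformly close to the embedding, so its image has interior by degree theory. But the image lies in $\phi^{-1}(S)$, a contradiction.
\end{proof}

By Nagano's theorem \cite{Na}, an analytic distribution that is not bracket generating falls under case (2). Thus an analytic distribution of rank at least $2$ satisfies the conclusion of Theorem \ref{thm:main} if and only if it is bracket generating and $\dim M\geq4$.

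\end{document}
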